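\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand\Erw{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\Po{\mathrm{Po}}
\newcommand\eul{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\head[1]{\smallskip\noindent\textbf{\emph{#1}}}

\begin{document}

\title{\bf Gaining on the 3-SAT Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The satisfiability threshold $r_k$ of random $k$-SAT is known exactly once $k$ exceeds a large unspecified constant.
For small $k$ the upper bounds have recently reached the values predicted by the cavity method, but the lower bounds lag far behind.
The records $r_3\geq3.52$ (Hajiaghayi, Sorkin; Kaporis, Kirousis, Lalas) and $r_4\geq8.09$ (Vorobyev) have stood for about twenty years.
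The difficulty is that the second moment method, which is accurate for long clauses, performs poorly for short ones.
We develop a way to \emph{transfer lower bounds from long clauses to short clauses}.
Namely, we prove that $r_k^2\geq c_k\,r_{2k-2}$ for every $k\geq3$, with an explicit constant $c_k$.
Together with a second moment estimate for $6$-SAT, this yields $r_3\geq3.75$ and $r_4\geq8.67$.
The proof reads the cost of inserting a variable as a measure of the noise sensitivity of the ground state energy.
It is self-contained, and its numerical steps can be checked on a pocket calculator.
\end{abstract}

\section{Introduction}

The cavity method of statistical physics predicts the satisfiability threshold of random $k$-SAT for every $k\geq3$~\cite{MMZ,MPZ}.
A long line of rigorous work has confirmed much of this prediction.
The threshold exists for all $k$~\cite{Carenini}, it never exceeds the predicted value~\cite{AV}, and it equals that value when $k$ is large enough~\cite{DSS}.

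What is missing is a matching \emph{lower bound for small $k$}.
The strong lower bounds for large $k$ all come from the second moment method, and their proofs rely on $2^{-k}$ being tiny.
For $k=3$, the case that has attracted the most attention, the best lower bound still comes from the analysis of a greedy algorithm.

The contribution of this paper is an inequality between the thresholds for \emph{different clause lengths}.
It allows us to apply the second moment method to long clauses, where it is accurate, and to carry the result down to short clauses.

To be precise, a \emph{random $k$-clause} on the variables $x_1,\ldots,x_n$ is a disjunction of $k$ independent, uniformly random literals.
Let $\Phi_k(n,m)$ be the conjunction of $m$ independent random $k$-clauses.
Writing `w.h.p.' for `with probability tending to $1$ as $n\to\infty$', we set
$$r_k=\sup\{r\geq0:\Phi_k(n,\lfloor rn\rfloor)\mbox{ is satisfiable w.h.p.}\}.$$
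For $k\geq3$, lower bounds on $r_k$ remain valid if repeated clauses, or repeated variables within a clause, are forbidden.
Indeed, this amounts to conditioning on an event of probability $\Omega(1)$.

By means of an asymmetric second moment argument, Coja-Oghlan and Panagiotou~\cite{Going} proved that
\begin{equation}\label{eqCP}
r_k\geq2^k\ln2-\tfrac32\ln2-\eps_k,\qquad\mbox{where $\eps_k\to0$ as $k\to\infty$.}
\end{equation}
They later replaced $\frac32\ln2$ by the correct constant $(1+\ln2)/2$~\cite{Asymptotic}.
Ding, Sly and Sun~\cite{DSS} then determined $r_k$ for all $k\geq k_0$.
Hence the only room for improving on~(\ref{eqCP}) and its successors is at $k<k_0$.
Since neither $\eps_k$ nor $k_0$ is explicit, these results give no numerical bound for any particular $k$.
For the two shortest clause lengths the best bounds known to us are
\begin{equation}\label{eqOld}
3.52\leq r_3\leq4.2668,\qquad 8.09\leq r_4\leq9.9324.
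\end{equation}
The lower bounds are from~\cite{HS,KKL} and~\cite{Vorobyev}, respectively.
The upper bounds are from~\cite{AV} and are conjectured to be tight up to rounding.

\begin{theorem}\label{Thm_main}
We have $r_3\geq3.75$ and $r_4\geq8.67$.
\end{theorem}

This removes about $30\%$ of each of the gaps in~(\ref{eqOld}).
Theorem~\ref{Thm_main} is a consequence of an inequality that holds for all clause lengths.
The function
$$R(x)=\frac1x-\frac1{\eul^x-1}\qquad(x>0)$$
has derivative $(2\sinh(x/2))^{-2}-x^{-2}<0$ and decreases from $1/2$ to $0$.
For $k\geq3$ let $\xi_k$ be the solution of $R(\xi_k)=1/k$, and put
\begin{equation}\label{eqck}
c_k=\frac2k+\frac{2(k-1)}{k^2}\,\xi_k.
\end{equation}
Thus $c_3\approx1.622$ and $c_4\approx1.848$.

\begin{theorem}\label{Thm_transfer}
For every $k\geq3$ we have $r_k^2\geq c_k\cdot r_{2k-2}$.
\end{theorem}

For $k\geq5$ we obtain no new numerical bound from Theorem~\ref{Thm_transfer}.
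Its use lies at $k=3$ and $k=4$, where the second moment method is weakest.
The next section derives Theorem~\ref{Thm_main} and explains why the length $2k-2$ appears.

\section{Long clauses and short clauses}\label{Sec_idea}

\head{Satisfying almost all clauses.}
It is convenient to count violated clauses.
Let $H_k(n,r)$ be the least number of clauses that an assignment violates in a formula of $\Po(rn)$ independent random $k$-clauses.
The \emph{ground state energy} is
$$u_k(r)=\limsup_{n\to\infty}\frac1n\Erw[H_k(n,r)].$$
The following recent result shows that it suffices to prove $u_k(r)=0$.
It is due to OpenAI~\cite{OAIcomp} for $k=3$ and appears in Panchenko~\cite{PanchenkoSAT} for all $k$, building on Carenini~\cite{Carenini}.
We reproduce a condensed proof in Section~\ref{Sec_zero}.

\begin{lemma}[\cite{OAIcomp,PanchenkoSAT}]\label{Lemma_zero}
Let $k\geq3$ and $r>0$.
If $r<r_k$, then $u_k(r)=0$.
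If $u_k(r)=0$, then $r_k\geq r$.
\end{lemma}

\head{Starting from length six.}
Achlioptas and Peres~\cite{AP} applied the second moment method to \emph{balanced} assignments, under which half of all literal occurrences are true.
For $k=3$ this gives only $2.68$.
But for $k=6$ their method already reaches about $94\%$ of the upper bound $43.38$ from~\cite{AV}.
As their table omits $k=6$, we carry out the calculation in Section~\ref{Sec_six}.

\begin{proposition}\label{Prop_six}
We have $r_6\geq40.7$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
For $0<x<k$ the inequality $R(x)>1/k$ is equivalent to $\eul^x>1+kx/(k-x)$.
Since
$$\eul^{2.149}>8.576>1+\frac{3\cdot2.149}{0.851},\qquad
\eul^{3.5935}>36.361>1+\frac{4\cdot3.5935}{0.4065},$$
we have $\xi_3>2.149$ and $\xi_4>3.5935$.
Hence $c_3>1.62177$ and $c_4>1.8475$.
Proposition~\ref{Prop_six} and two applications of Theorem~\ref{Thm_transfer} give
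\[r_4^2\geq1.8475\cdot40.7>8.6714^2,\qquad r_3^2\geq1.62177\cdot8.6714>3.75^2.\qedhere\]
\end{proof}

\head{The price of a clause.}
The rest of this section is an informal guide to the proof of Theorem~\ref{Thm_transfer}.
Let $K=2k-2$, let $\beta<r_K$, and consider a random $k$-SAT formula of density $\alpha>r_k$.
Let $\delta_j$ be the expected increase in the least number of violated clauses when we add one random $j$-clause.
We think of $\delta_j$ as the price of a $j$-clause.
We are going to trap the ratio of two prices:
\begin{equation}\label{eqTrap}
\frac{c_k}\alpha\leq\frac{\delta_K}{\delta_k}\leq\frac\alpha\beta.
\end{equation}
Comparing the two ends yields $\alpha^2\geq c_k\beta$.

Both halves of~(\ref{eqTrap}) come from the cost of inserting a new variable together with its clauses.
If these are $k$-clauses at density $\alpha$, the cost must be high, because the energy grows linearly in $n$.
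If they are $K$-clauses at density $\beta$, the cost must be low, because $K$-SAT is satisfiable at that density.
The cost turns out to be a convex function of the numbers of clauses of the two kinds, and we know its gradient in the first case.
The tangent inequality then gives the right half of~(\ref{eqTrap}).

\head{Resolvents and noise.}
Suppose that the new variable occurs $\Po(s)$ times with each sign.
Its two truth values leave two independent batches of $(k-1)$-clauses, and we keep the cheaper one.
If each batch is a single clause, we pay for their resolvent, which has length $2k-2$.
Thus $\delta_K$ governs the cost for small $s$.
However, the relevant value $s=k\alpha/2$ is not small.

To bridge this distance, we first add a sublinear supply of random $(k-1)$-clauses to the formula.
The two truth values then produce two copies of the formula that differ by resampling a small part of this supply.
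The saving from choosing the better copy is half the expected difference of their energies.
This is a noise sensitivity, so it has an orthogonal expansion with non-negative weights.
Consequently, the cost is a non-negative combination of rescaled copies of the single function $x-1+\eul^{-x}$.
An elementary inequality for this function gives the left half of~(\ref{eqTrap}).

\head{How much further?}
Any better lower bound on $r_6$ or $r_4$ improves Theorem~\ref{Thm_main} at once.
An explicit version of the asymmetric argument from~\cite{Going} would be a natural source.
Yet Theorem~\ref{Thm_transfer} alone cannot reach the predicted threshold.
Even the conjectured value of $r_4$ would give only about $4.01$ for $k=3$.

\section{Related work}

Friedgut~\cite{Friedgut} proved that random $k$-SAT has a sharp threshold sequence.
Carenini~\cite{Carenini} showed that this sequence converges for every $k\geq3$, and another proof is given in~\cite{OAIlimit}.
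Panchenko~\cite{PanchenkoSAT} characterised the limit by the zero-temperature M\'ezard--Parisi variational formula.
A single trial point in that formula can only certify an upper bound on $r_k$.
The number $r_3$ is also known to be computable~\cite{OAIcomp}.
As far as we know, these results have not led to better numerical lower bounds.

The lower bounds for $k=3$ were obtained by analysing increasingly refined algorithms, ending with~\cite{HS,KKL}.
Achlioptas and Moore~\cite{AM} brought the second moment method to the problem.
Achlioptas and Peres~\cite{AP} refined it to obtain $r_k\geq2^k\ln2-O(k)$ and explicit bounds such as $r_4\geq7.91$ and $r_5\geq18.79$.
Vorobyev~\cite{Vorobyev} raised the bound for $k=4$ to $8.09$.
Like these arguments, ours does not provide an efficient algorithm for finding a satisfying assignment.

Several of our tools come from the theory of spin glasses.
The comparison of systems with $n$ and $n+1$ variables is the scheme of Aizenman, Sims and Starr~\cite{ASS}.
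Making a system insensitive to a few extra constraints is a form of stochastic stability~\cite{AC}, and our perturbation is modelled on that of Panchenko~\cite{PanchenkoSpin}.
Proposition~\ref{Prop_interpolation} below is an instance of the interpolation method~\cite{FL,Guerra,PT}.
We use it at zero temperature in terms of frozen variables, as do Bayati, Gamarnik and Tetali~\cite{BGT}.

The expansion of noise sensitivity in orthogonal polynomials is classical~\cite{BKS,LP}.
Achlioptas and Vorobyev~\cite{AV} show that the variable term of the Survey Propagation functional is convex in the intensity of incoming warnings, and they use the resulting tangent inequality for their upper bound.
We need an analogous convexity statement for the random formula itself.
The new steps here are the representation of the insertion cost in Lemma~\ref{Lemma_spectral} and its use to compare two clause lengths.

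\section{Preliminaries}

A \emph{cost function} on $n$ variables is a map $F:\{0,1\}^n\to\{0,1,2,\ldots\}$.
We identify a clause with the indicator function of the assignments that violate it, and a formula with the sum of its clauses.
A literal is \emph{blocked} in $F$ if it is false under every minimiser of $F$.
Let $\eta(F)$ be the fraction of the $2n$ literals that are blocked.

\begin{fact}\label{Fact_blocked}
For any clause $C$, the difference $\min(F+C)-\min F$ equals $1$ if all literals of $C$ are blocked in $F$, and $0$ otherwise.
For a random $j$-clause its expectation is $\eta(F)^j$.
\end{fact}

Indeed, since $F$ is integer-valued, the minimum rises by one if every minimiser violates $C$, and is unchanged otherwise.
We also need two standard properties of the Poisson distribution.

\begin{fact}\label{Fact_Poisson}
Let $X$ have distribution $\Po(s)$.
If $f$ has bounded increments, then $\frac{d}{ds}\Erw f(X)=\Erw[f(X+1)-f(X)]$.
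For $s>0$, the total variation distance of $X$ and $X+1$ equals $\Erw|X-s|/(2s)\leq s^{-1/2}$.
\end{fact}

The Charlier polynomials $P_0,P_1,\ldots$ for $\Po(s)$ are defined by
$$g_z(x)=\eul^{-sz}(1+z)^x=\sum_{d\geq0}\sqrt{s^d/d!}\;P_d(x)z^d.$$
They form an orthonormal basis of $L^2(\Po(s))$.

\begin{fact}\label{Fact_Charlier}
Let $\theta\in[0,1]$, and let $X_0,X_1,X_2$ be independent Poisson variables with means $\theta s$, $(1-\theta)s$, $(1-\theta)s$.
Then $\Erw[P_d(X_0+X_1)P_{d'}(X_0+X_2)]=\theta^d\,\mathbf1\{d=d'\}$.
\end{fact}

This follows by comparing coefficients in the identity $\Erw[g_z(X_0+X_1)g_{z'}(X_0+X_2)]=\exp(\theta szz')$.

\smallskip\noindent{\bf Notation.}
We write $B_j(s)$ for the sum of $\Po(s)$ independent random $j$-clauses.
Random objects are independent unless we say otherwise.
Asymptotic notation refers to $n\to\infty$ unless another limit is indicated.
Implied constants may depend on $k$ and on the densities.

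\section{The cavity function}\label{Sec_cavity}

\emph{In Sections~\ref{Sec_cavity}--\ref{Sec_shape} we fix $k\geq3$, $K=2k-2$ and $\alpha,\beta>0$ such that $u_k(\alpha)>0$ and $u_K(\beta)=0$.
We set}
$$\lambda=k\alpha/2,\qquad\kappa=K\beta/2,\qquad\gamma=u_k(\alpha)/2,\qquad M=\sqrt n.$$

\subsection{The construction}

\head{Stars.}
For $s,t\geq0$ let $B,B'$ be independent copies of $B_{k-1}(s)+B_{K-1}(t)$.
The \emph{star} $S(s,t)$ is the cost function
$$\sigma\mapsto\min\{B(\sigma),B'(\sigma)\}.$$
It arises by optimising over a new variable that occurs, with each sign, in $\Po(s)$ clauses of length $k$ and in $\Po(t)$ clauses of length $K$.
For any cost function $F$,
\begin{equation}\label{eqStar}
\min(F+S(s,t))=\min\{\min(F+B),\,\min(F+B')\}.
\end{equation}

\head{The perturbed formula.}
Let $\Psi_n$ be the sum of the following six independent families of cost functions on $n$ variables:
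\begin{itemize}
\item the \emph{main part} $B_k(\alpha n)$;
\item the three batches $B_{k-1}(M)$, $B_{K-1}(M)$ and $B_K(M)$;
\item $\Po(M)$ independent copies of $S(\lambda,0)$, and $\Po(M)$ independent copies of $S(0,\kappa)$.
\end{itemize}
We call the last five families the \emph{reservoir}.
The families are kept distinct even when $K-1=k$.
The distribution of $\Psi_n$ is invariant under permuting the variables and flipping their signs.
Define
$$\delta_j(n)=\Erw[\eta(\Psi_n)^j],\qquad V_n(s,t)=\Erw[\min(\Psi_n+S(s,t))-\min\Psi_n].$$

The reservoir makes $\Psi_n$ insensitive to small changes.
A \emph{bounded modification} of $\Psi_n$ is obtained by lowering the six Poisson means by $O(1)$ and then adding further independent members to the families.
The number added to each family is either a constant or Poisson with mean $O(1)$.

\begin{lemma}\label{Lemma_stable}
Let $\Psi'$ be a bounded modification of $\Psi_n$.
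Then $\Psi'$ and $\Psi_n$ have total variation distance $o(1)$.
Moreover, uniformly for bounded $s,t$ and for $j\in\{k-1,k,K-1,K\}$,
\begin{align}
\Erw[\min(\Psi'+S(s,t))-\min\Psi']&=V_n(s,t)+o(1),\label{eqAddStar}\\
\Erw[\min(\Psi'+B_j(s))-\min\Psi']&=s\,\delta_j(n)+o(1).\label{eqAddBatch}
\end{align}
\end{lemma}
\begin{proof}
Each family has a Poisson number of members with mean $\Omega(M)$.
By Fact~\ref{Fact_Poisson}, each added member moves the distribution by $O(M^{-1/2})$ in total variation.
Lowering a mean by $O(1)$ is the reverse of adding $\Po(O(1))$ members.
This proves the first assertion.

The map $F\mapsto\Erw[\min(F+S(s,t))-\min F]$ takes values in $[0,s+t]$, so~(\ref{eqAddStar}) follows.
By Facts~\ref{Fact_blocked} and~\ref{Fact_Poisson}, the left side of~(\ref{eqAddBatch}) equals $\int_0^s\Erw[\eta(\Psi'+B_j(x))^j]\,dx$.
The integrand is $\delta_j(n)+O(M^{-1/2})$ by the same total variation estimate.
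\end{proof}

\head{Passing to a limit.}
Because $\Psi_n$ dominates its main part, $\limsup n^{-1}\Erw[\min\Psi_n]\geq2\gamma$.
Hence there are infinitely many $n$ with
\begin{equation}\label{eqIncrement}
\Erw[\min\Psi_{n+1}]-\Erw[\min\Psi_n]\geq\gamma.
\end{equation}
Further, $V_n(s,t)$ is the Poisson average of a function of the four clause counts in the star.
The increments of that function lie in $[0,1]$.
By Fact~\ref{Fact_Poisson}, every partial derivative of $V_n$ of order $i\geq1$ is therefore at most $4^i$ in absolute value.
Also, $V_n(0,0)=0$.

By the Arzel\`a--Ascoli theorem, we can choose a sequence of $n$ satisfying~(\ref{eqIncrement}) along which
$$\delta_k(n)\to\delta_k,\qquad\delta_K(n)\to\delta_K,\qquad V_n\to V.$$
Here $V$ is smooth on $[0,\infty)^2$, and $V_n$ and its derivatives converge locally uniformly.
Derivatives on the boundary are one-sided.
We call $V$ the \emph{cavity function}.
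Until the end of Section~\ref{Sec_shape}, limits in $n$ are taken along this sequence.

\subsection{Proof of Theorem~\ref{Thm_transfer}}

We need three facts about $V$.
The first two are proved in Section~\ref{Sec_adding}.
They express that the energy is positive at density $\alpha$ and vanishes at density $\beta$, respectively.

\begin{proposition}\label{Prop_cavity}
We have $V(\lambda,0)\geq(k-1)\alpha\delta_k+\gamma$.
Moreover, $\partial_sV(\lambda,0)=2\delta_k$ and $\partial_tV(\lambda,0)=2\delta_K$.
\end{proposition}

\begin{proposition}\label{Prop_interpolation}
We have $V(0,\kappa)\leq(K-1)\beta\delta_K$.
\end{proposition}

The third fact is proved in Section~\ref{Sec_shape}.

\begin{proposition}\label{Prop_shape}
The function $V$ is convex.
Furthermore, there are $a,b>0$ with $2(ka-1)/(bk^2)=c_k$ such that
$$V(\lambda,0)\leq(1-a)\lambda\,\partial_sV(\lambda,0)+2b\lambda^2\delta_K.$$
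\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_transfer}]
By convexity and Propositions~\ref{Prop_cavity} and~\ref{Prop_interpolation},
\begin{align*}
(K-1)\beta\delta_K\geq V(0,\kappa)&\geq V(\lambda,0)-\lambda\,\partial_sV(\lambda,0)+\kappa\,\partial_tV(\lambda,0)\\
&\geq(k-1)\alpha\delta_k+\gamma-k\alpha\delta_k+K\beta\delta_K.
\end{align*}
Rearranging, we get
\begin{equation}\label{eqUpperHalf}
\alpha\delta_k\geq\beta\delta_K+\gamma.
\end{equation}
In particular, $\delta_k>0$.
Next, Propositions~\ref{Prop_cavity} and~\ref{Prop_shape} give
$$(k-1)\alpha\delta_k\leq(1-a)k\alpha\delta_k+\tfrac12bk^2\alpha^2\delta_K.$$
This says that $c_k\delta_k\leq\alpha\delta_K$.
With~(\ref{eqUpperHalf}) we obtain $c_k\beta\delta_k\leq\alpha\beta\delta_K\leq\alpha^2\delta_k$, and so $\alpha^2\geq c_k\beta$.

By Lemma~\ref{Lemma_zero}, our standing assumptions hold for every $\alpha>r_k$ and every $0<\beta<r_K$.
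Letting $\alpha\downarrow r_k$ and $\beta\uparrow r_K$ completes the proof.
\end{proof}

\section{Adding variables}\label{Sec_adding}

\subsection{Proof of Proposition~\ref{Prop_cavity}}

Let $\Psi^-$ be defined like $\Psi_n$, but with main part $B_k(\alpha n-(k-1)\alpha)$.
Let $B,B'$ be independent copies of $B_{k-1}(\lambda)$.
Define a cost function $\Psi^+$ on $n+1$ variables by
$$\Psi^+(\sigma,0)=\Psi^-(\sigma)+B(\sigma),\qquad\Psi^+(\sigma,1)=\Psi^-(\sigma)+B'(\sigma)\qquad(\sigma\in\{0,1\}^n).$$

\begin{lemma}\label{Lemma_coupling}
There is a coupling such that $\Erw\|\Psi_{n+1}-\Psi^+\|_\infty=o(1)$.
In particular, $\Psi_{n+1}=\Psi^+$ w.h.p.
\end{lemma}
\begin{proof}
Split the main part of $\Psi_{n+1}$ into four independent Poisson families.
The number of clauses that avoid the variable $x_{n+1}$ has mean
$$\alpha(n+1)\Big(\frac n{n+1}\Big)^k=\alpha n-(k-1)\alpha+O(1/n).$$
For each sign, the number of clauses in which $x_{n+1}$ occurs exactly once, and with that sign, has mean $\lambda+O(1/n)$.
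Deleting this occurrence leaves a random $(k-1)$-clause on $x_1,\ldots,x_n$.
The number of remaining clauses has mean $O(1/n)$.
Hence we can match the main part of $\Psi_{n+1}$ with the main part of $\Psi^-$ and with $B,B'$, up to $O(1/n)$ clauses in expectation.

From each reservoir family of $\Psi_{n+1}$ we drop $\Po(\sqrt{n+1}-\sqrt n)$ members by thinning.
In the remaining members we replace every literal on $x_{n+1}$ by a fresh random literal on $x_1,\ldots,x_n$.
The result is distributed as the reservoir of $\Psi^-$.
A dropped member has expected supremum norm $O(1)$.
Each replacement changes the cost function by at most one, and the expected number of replacements is $O(M/n)$.
Thus the total expected error is $o(1)$.
The last assertion follows because cost functions are integer-valued.
\end{proof}

By~(\ref{eqStar}), $\min\Psi^+$ is distributed as $\min(\Psi^-+S(\lambda,0))$.
Moreover, $\Psi_n$ is distributed as $\Psi^-+B_k((k-1)\alpha)$.
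Therefore, Lemmas~\ref{Lemma_stable} and~\ref{Lemma_coupling} yield
\begin{align*}
\Erw[\min\Psi_{n+1}]&=\Erw[\min\Psi^-]+V_n(\lambda,0)+o(1),\\
\Erw[\min\Psi_n]&=\Erw[\min\Psi^-]+(k-1)\alpha\delta_k(n)+o(1).
\end{align*}
Subtracting and using~(\ref{eqIncrement}), we obtain the first assertion of the proposition.

To compute the gradient, write $D_{k-1}=\partial_sV_n(\lambda,0)$ and $D_{K-1}=\partial_tV_n(\lambda,0)$, and let $j\in\{k-1,K-1\}$.
Adding a clause to $B$ raises the right side of~(\ref{eqStar}) if and only if $\min(F+B)<\min(F+B')$ and the clause raises $\min(F+B)$.
The two batches play symmetric roles.
Hence Facts~\ref{Fact_blocked} and~\ref{Fact_Poisson} give
$$D_j=2\,\Erw\big[\mathbf1\{\min(\Psi_n+B)<\min(\Psi_n+B')\}\cdot\eta(\Psi_n+B)^j\big].$$
By Lemma~\ref{Lemma_stable} we may replace $\Psi_n$ by $\Psi^-$ at the expense of an error $o(1)$.

The event $\min(\Psi^-+B)<\min(\Psi^-+B')$ says precisely that the literal $x_{n+1}$ is blocked in $\Psi^+$.
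On this event the minimisers of $\Psi^+$ are the pairs $(\sigma,0)$ such that $\sigma$ minimises $\Psi^-+B$.
Thus $\eta(\Psi^+)=\eta(\Psi^-+B)+O(1/n)$ on this event.
Lemma~\ref{Lemma_coupling} now shows that
\begin{equation}\label{eqGradient}
D_j=2\,\Erw\big[\mathbf1\{x_{n+1}\mbox{ is blocked in }\Psi_{n+1}\}\cdot\eta(\Psi_{n+1})^j\big]+o(1)=2\delta_{j+1}(n+1)+o(1).
\end{equation}
In the last step we used the symmetry of $\Psi_{n+1}$ to average over all $2n+2$ literals.

Finally, the minimisers of $\Psi^-+\min\{B,B'\}$ are the restrictions of the minimisers of $\Psi^+$ to $x_1,\ldots,x_n$.
So the values of $\eta$ for these two cost functions differ by $O(1/n)$.
The first of them is a bounded modification of $\Psi_n$.
Consequently, Lemmas~\ref{Lemma_stable} and~\ref{Lemma_coupling} give $\delta_{j+1}(n+1)=\delta_{j+1}(n)+o(1)$.
Taking the limit in~(\ref{eqGradient}) completes the proof.
\qed

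\subsection{Proof of Proposition~\ref{Prop_interpolation}}

Fix an integer $N\geq1$, independent of $n$, and introduce $N$ new variables.
For $\theta\in[0,1]$ let $F_\theta$ be the sum of $\Psi_n$ and of
\begin{itemize}
\item $\Po(\theta\beta N)$ random $K$-clauses on the new variables,
\item $\Po(\theta(K-1)\beta N)$ random $K$-clauses on the old variables, and
\item $\Po((1-\theta)K\beta N)$ clauses made of one random new literal and $K-1$ random old literals.
\end{itemize}
Let $p$ and $q$ be the fractions of the new and of the old literals, respectively, that are blocked in $F_\theta$.
By Facts~\ref{Fact_blocked} and~\ref{Fact_Poisson} and the inequality of arithmetic and geometric means,
$$\frac d{d\theta}\Erw[\min F_\theta]=\beta N\cdot\Erw\big[p^K+(K-1)q^K-Kpq^{K-1}\big]\geq0.$$
Hence $\Erw[\min F_0]\leq\Erw[\min F_1]$.

In $F_0$ each of the $2N$ new literals lies in $\Po(\kappa)$ clauses, independently.
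Optimising over the new variables therefore leaves $\Psi_n$ plus $N$ independent copies of $S(0,\kappa)$.
Applying~(\ref{eqAddStar}) $N$ times, we get
$$\Erw[\min F_0]=\Erw[\min\Psi_n]+NV_n(0,\kappa)+o(1).$$
In $F_1$ the old and the new variables do not interact.
Thus~(\ref{eqAddBatch}) gives
$$\Erw[\min F_1]=\Erw[\min\Psi_n]+(K-1)\beta N\delta_K(n)+\Erw[H_K(N,\beta)]+o(1).$$
Letting $n\to\infty$, we find $V(0,\kappa)\leq(K-1)\beta\delta_K+\Erw[H_K(N,\beta)]/N$.
The last term tends to $0$ as $N\to\infty$, because $u_K(\beta)=0$.
\qed

\section{The shape of the cavity function}\label{Sec_shape}

\subsection{Outline}

In this section we prove Proposition~\ref{Prop_shape}.
We start with the behaviour of $V$ near the origin.
This is the only place where the choice $K=2k-2$ matters.

\begin{lemma}\label{Lemma_resolvent}
As $s\to0$ we have $V(s,0)=s^2\delta_K+O(s^3)$.
\end{lemma}
\begin{proof}
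If one of its two batches is empty, the star $S(s,0)$ vanishes.
With probability $s^2\eul^{-2s}$ the batches consist of single clauses $C,C'$.
In this case the star is the clause $C\vee C'$, which is a random $K$-clause.
In all other cases the star involves at least three clauses, and its cost is at most their number.
These cases contribute $O(s^3)$.
Hence Fact~\ref{Fact_blocked} gives $V_n(s,0)=s^2\delta_K(n)+O(s^3)$, uniformly in $n$.
\end{proof}

The global shape of $V$ is governed by the convex function
$$\varphi(x)=x-1+\eul^{-x}.$$
The following lemma, proved in Section~\ref{Sec_spectral}, is the main step.

\begin{lemma}\label{Lemma_spectral}
There are numbers $W_n(d,d')\geq0$, indexed by integers $d,d'\geq0$, with $\sum_{d,d'}(d+d')W_n(d,d')<\infty$ such that
$$U_n(s,t)=\sum_{d,d'}W_n(d,d')\,\varphi\Big(\frac{ds+d't}M\Big)$$
converges to $V(s,t)$ for all $s,t\geq0$.
\end{lemma}

Linear inequalities for $\varphi$ therefore carry over to $V$.
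In Section~\ref{Sec_calculus} we derive the one that we need.

\begin{lemma}\label{Lemma_calculus}
There are $a,b>0$ with $2(ka-1)/(bk^2)=c_k$ such that, with $L=a/b$,
$$\varphi(x)\leq(1-a)x\varphi'(x)+b\min\{x^2,Lx\}\qquad\mbox{for all }x\geq0.$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_shape}]
Each $U_n$ is convex, and hence so is $V$.
The inequality $(2+x)\eul^{-x}\geq2-x$ shows that $\varphi(x)\geq x^2/(2+x)$ for $x\geq0$.
Thus, for every $\eps>0$,
$$\min\{x^2,Lx\}\leq\frac{(2+\eps L)x^2}{2+\eps x}\leq\frac{2+\eps L}{\eps^2}\,\varphi(\eps x).$$
Insert this in Lemma~\ref{Lemma_calculus}, set $x=d\lambda/M$, and sum with the weights $W_n(d,d')$.
As $\sum dW_n(d,d')<\infty$, we may differentiate $U_n$ term by term.
We obtain
$$U_n(\lambda,0)\leq(1-a)\lambda\,\partial_sU_n(\lambda,0)+\frac{b(2+\eps L)}{\eps^2}\,U_n(\eps\lambda,0).$$
The convex functions $U_n(\cdot,0)$ converge pointwise to the differentiable function $V(\cdot,0)$.
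Hence their derivatives converge at the interior point $\lambda$, and the last inequality also holds for $V$.
Now let $\eps\to0$.
By Lemma~\ref{Lemma_resolvent}, the final term tends to $2b\lambda^2\delta_K$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma_spectral}}\label{Sec_spectral}

Write $\Psi_n=Y+B_{k-1}(M)+B_{K-1}(M)$, where $Y$ is the sum of the other four families.
The two displayed batches are determined by the multiplicities of all possible clauses.
These are finitely many independent Poisson variables.
The products of their Charlier polynomials form an orthonormal basis.
We say that such a product has \emph{degree} $(d,d')$ if its total degree is $d$ in the multiplicities of the first batch and $d'$ in those of the second.

For each integer $h\geq1$ and each value of $Y$, expand $\mathbf1\{\min\Psi_n\geq h\}$ in this basis.
Let $W_n(d,d')$ be the sum of the squared coefficients of degree $(d,d')$, averaged over $Y$ and summed over $h$.

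Given $s,t\geq0$, put $\theta=\eul^{-s/M}$, $\theta'=\eul^{-t/M}$ and
$$\Psi^\circ=Y+B_{k-1}(\theta M)+B_{K-1}(\theta'M).$$
Obtain $\Psi'$ and $\Psi''$ by adding to $\Psi^\circ$ two independent copies of $B_{k-1}((1-\theta)M)+B_{K-1}((1-\theta')M)$, one for each.
Then both $\Psi'$ and $\Psi''$ are distributed as $\Psi_n$, and their multiplicities are correlated as in Fact~\ref{Fact_Charlier}.
Since the minima are non-negative integers,
$$|\min\Psi'-\min\Psi''|=\sum_{h\geq1}\big(\mathbf1\{\min\Psi'\geq h\}-\mathbf1\{\min\Psi''\geq h\}\big)^2.$$
Therefore, Parseval's identity and Fact~\ref{Fact_Charlier} yield the exact formula
\begin{equation}\label{eqNoise}
\frac12\Erw|\min\Psi'-\min\Psi''|=\sum_{d,d'}W_n(d,d')\big(1-\eul^{-(ds+d't)/M}\big).
\end{equation}

We first use~(\ref{eqNoise}) with $n$ fixed, $t=0$ and $s\downarrow0$.
With probability $2s+o(s)$, exactly one clause is added in total.
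In this case the expected difference of the minima is $\Erw[\eta(\Psi^\circ)^{k-1}]$, which tends to $\delta_{k-1}(n)$ as $s\downarrow0$.
Outcomes with two or more added clauses contribute $O(s^2)$.
Thus the left side of~(\ref{eqNoise}) is $s\,\delta_{k-1}(n)+o(s)$.
Divide by $s$ and apply monotone convergence on the right side.
Arguing in the same way for $t$, we get
\begin{equation}\label{eqSlopes}
\sum_{d,d'}\frac dM\,W_n(d,d')=\delta_{k-1}(n),\qquad\sum_{d,d'}\frac{d'}M\,W_n(d,d')=\delta_{K-1}(n).
\end{equation}
In particular, both sums are finite.

Now fix $s,t$ and let $n\to\infty$.
Then $(1-\theta)M\to s$ and $(1-\theta')M\to t$, so $\Psi^\circ$ is a bounded modification of $\Psi_n$.
By~(\ref{eqStar}), Lemma~\ref{Lemma_stable} and the uniform Lipschitz continuity of $V_n$,
\begin{align*}
V_n(s,t)&=\Erw\big[\min\{\min\Psi',\min\Psi''\}-\min\Psi^\circ\big]+o(1)\\
&=\Erw[\min\Psi'-\min\Psi^\circ]-\tfrac12\Erw|\min\Psi'-\min\Psi''|+o(1)\\
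&=s\,\delta_{k-1}(n)+t\,\delta_{K-1}(n)-\tfrac12\Erw|\min\Psi'-\min\Psi''|+o(1).
\end{align*}
By~(\ref{eqNoise}) and~(\ref{eqSlopes}), the last line equals $U_n(s,t)+o(1)$.
\qed

\subsection{Proof of Lemma~\ref{Lemma_calculus}}\label{Sec_calculus}

Let $y(x)=x/(1-\eul^{-x})$ for $x>0$.
Then $y'>0$ and $y(x)=1+x-xR(x)$.
In particular, (\ref{eqck}) reads $c_k=2y(\xi_k)/k$.
Set
$$b=-\frac{R'(\xi_k)}{y'(\xi_k)}>0,\qquad a=\frac1k+b\,y(\xi_k)>0.$$
Then $2(ka-1)/(bk^2)=c_k$.
For real $x$ consider
$$\Delta(x)=(1-a)x\varphi'(x)+bx^2-\varphi(x)=1-ax+bx^2-\big(1+(1-a)x\big)\eul^{-x}.$$
We have $\Delta(0)=\Delta'(0)=0$.
For $x>0$ we can write
$$\Delta(x)=x(1-\eul^{-x})\big(R(x)-a+b\,y(x)\big),$$
so the choice of $a,b$ gives $\Delta(\xi_k)=\Delta'(\xi_k)=0$.

The third derivative $\Delta'''(x)=(1+(1-a)(x-3))\eul^{-x}$ has at most one real zero, counted with multiplicity.
By Rolle's theorem, $\Delta$ has at most four.
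Hence $0$ and $\xi_k$ are its only zeros, and both have multiplicity exactly two.
Thus $\Delta$ never changes sign.
As $\Delta(x)\to\infty$ for $x\to\infty$, we conclude that $\Delta\geq0$.
This proves the lemma for $x\leq L$.

For $x>L$ the assertion reads $\varphi(x)\leq x\varphi'(x)+ax(1-\varphi'(x))$.
This holds because $\varphi(x)\leq x\varphi'(x)$ and $\varphi'(x)\leq1$.
\qed

\section{Proof of Proposition~\ref{Prop_six}}\label{Sec_six}

\subsection{The two moments}

The method of this section is that of Achlioptas and Peres~\cite{AP}.
Let $r=40.7$ and $m=\lfloor rn\rfloor$.
Let $Z$ count the satisfying assignments of $\Phi=\Phi_6(n,m)$ under which exactly $3m$ literal occurrences are false.
For $q>0$, give a clause with $f$ false literals the weight $q^{f-3}\mathbf1\{f<6\}$.
If an assignment is counted by $Z$, the product of its $m$ clause weights equals $1$.

Encode `false' by $+1$ and `true' by $-1$.
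The Fourier coefficient of the weight function at a set of $j$ of the six positions is
$$w_j(q)=\frac{(q-1)^j(q+1)^{6-j}-q^6}{64q^3}.$$
Suppose that two assignments differ on $zn$ variables.
The expected product of the two weights of a random clause is then $G(z,q)/64$, where
\begin{align}
G(z,q)&=64\sum_{j=0}^6\binom6jw_j(q)^2(1-2z)^j\label{eqFourier}\\
&=\Big(2+(1-z)\frac{(q-1)^2}q\Big)^6-2\big(q-z(q-1)\big)^6+(1-z)^6q^6.\label{eqInclusion}
\end{align}
The first expression holds because the two truth values of a random literal have correlation $1-2z$.
The second follows by inclusion and exclusion.

The function
$$Q(q)=64w_0(q)=q^{-3}+6q^{-2}+15q^{-1}+20+15q+6q^2$$
is strictly convex on $(0,\infty)$.
Let $q_0$ be its minimiser, and put $G_0=Q(q_0)^2/64$.
Direct evaluation gives $Q(1.03525)>62.948107$ and $-0.0002<Q'(1.03525)<0<Q'(1.0353)$.
Hence
\begin{equation}\label{eqq0}
1.03525<q_0<1.0353,\qquad Q(q_0)>62.9481,\qquad G_0>61.91348.
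\end{equation}
Let $\chi(z)=-z\ln z-(1-z)\ln(1-z)$.

\begin{lemma}\label{Lemma_overlap}
For every $z\in[0,1]$ there is $q>0$ such that $r\ln(G(z,q)/G_0)\leq\ln2-\chi(z)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_six}]
Tilt the distribution of the number $f$ of false literals in a clause by its weight at $q=q_0$.
The tilted distribution has support $\{0,\ldots,5\}$, and its mean is $3$ because $Q'(q_0)=0$.
Hence the local limit theorem gives
$$\Erw[Z]=\Theta(n^{-1/2})\,2^nw_0(q_0)^m=\Theta(n^{-1/2})\,2^n(G_0/64)^{m/2}.$$
Further, by Lemma~\ref{Lemma_overlap} and the bounds $\binom ni\leq\eul^{n\chi(i/n)}$ and $m\leq rn$,
$$\Erw[Z^2]\leq2^n\sum_{i=0}^n\binom ni\inf_{q>0}\big(G(i/n,q)/64\big)^m\leq(n+1)\,4^n(G_0/64)^m.$$
Thus $\pr[\min\Phi=0]\geq\Erw[Z]^2/\Erw[Z^2]=\Omega(n^{-2})$.

Changing one clause changes $\min\Phi$ by at most one.
So Azuma's inequality gives $\pr[\min\Phi=0]\leq\exp(-\Erw[\min\Phi]^2/(2m))$.
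It follows that $\Erw[\min\Phi]=O(\sqrt{n\ln n})$.
Passing to $\Po(rn)$ clauses changes this expectation by $O(\sqrt n)$.
Hence $u_6(40.7)=0$, and Lemma~\ref{Lemma_zero} applies.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma_overlap}}

By~(\ref{eqFourier}) we have $G(1-z,q)\leq G(z,q)$ for $z\leq1/2$.
So we may assume that $z\leq1/2$.

\smallskip\noindent{\bf Case 1: $0.15\leq z\leq1/2$.}
Take $q=q_0$ and let $\rho=1-2z\in[0,0.7]$.
Since $qw_0'(q)=3w_1(q)$, we have $w_1(q_0)=0$.
In other words, $(q_0-1)(q_0+1)^5=q_0^6$.
Consequently,
$$64q_0^3\,w_0(q_0)=\frac{2q_0^6}{q_0-1},\qquad64q_0^3\,|w_j(q_0)|\leq q_0^6\quad(2\leq j\leq6).$$
Thus $|w_j(q_0)|/w_0(q_0)\leq(q_0-1)/2<0.01765$ for $j\geq2$.
Now~(\ref{eqFourier}) yields
$$r\ln\frac{G(z,q_0)}{G_0}\leq40.7\cdot0.01765^2\,\rho^2\,(15+20\rho+15\rho^2+6\rho^3+\rho^4)\leq0.491\rho^2.$$
The claim follows because $\ln2-\chi(z)\geq\rho^2/2$.

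\smallskip
For $z\leq0.15$ we take $q=1.018$.
The first two sixth powers in~(\ref{eqInclusion}) are convex in $z$.
Bounding the first by its chord over $[0,1]$ and the second by its tangent at $0$, we get
$$\Big(2+(1-z)\frac{0.018^2}{1.018}\Big)^6\leq64+0.061133(1-z),\qquad(1.018-0.018z)^6\geq1.112978-0.11808z.$$
As $1.018^6<1.113$, it follows that
$$G(z,1.018)\leq g(z):=61.83518+0.1751z+1.113(1-z)^6.$$
By~(\ref{eqq0}) it suffices to show that
$$D(z)=40.7\ln\frac{g(z)}{61.91348}+\chi(z)-\ln2$$
is negative on $[0,0.15]$.
On this interval $62<g(z)<63$.
Moreover, $g''(z)=33.39(1-z)^4$ and
$$D''(z)=40.7\Big(\frac{g''(z)}{g(z)}-\frac{g'(z)^2}{g(z)^2}\Big)-\frac1{z(1-z)}.$$

\noindent{\bf Case 2: $0\leq z\leq0.06$.}
Here $22z(1-z)^5<1$, and therefore $D''(z)\leq22(1-z)^4-1/(z(1-z))<0$ for $z>0$.
So $D$ lies below its tangent at $z=0.0234$.
Direct evaluation gives
$$D(0.0234)<-0.00035,\qquad|D'(0.0234)|<0.001.$$
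Hence $D(z)<-0.00035+0.001\cdot0.04<0$.

\smallskip\noindent{\bf Case 3: $0.06\leq z\leq0.15$.}
Here $g''(z)>17.4$ and $|g'(z)|<5$, so that $D''(z)>11.2-0.3-17.8>-7$.
Thus $D$ exceeds its chord over this interval by at most $7\cdot0.09^2/8<0.0071$.
Direct evaluation gives
$$D(0.06)<-0.0085,\qquad D(0.15)<-0.029.$$
Hence $D(z)<0$ in this case as well.
\qed

\section{Proof of Lemma~\ref{Lemma_zero}}\label{Sec_zero}

\emph{The argument in this section follows~\cite{Carenini,OAIcomp,PanchenkoSAT}.
We include it to keep the paper self-contained.}

\smallskip
If $r<r_k$, then $H_k(n,r)=0$ w.h.p.
Since $H_k(n,r)$ is at most the number of clauses, the Cauchy--Schwarz inequality gives $u_k(r)=0$.

Conversely, assume that $u_k(r)=0$.
Let random $k$-clauses arrive in a Poisson process of rate one.
A \emph{$j$-candidate} is a partial assignment that leaves at most $j$ variables unassigned.
It \emph{violates} a clause if it makes all literals of the clause false.
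A collection of clauses \emph{eliminates} a set of candidates if each candidate violates one of the clauses.

Let $T_j$ be the time at which all $j$-candidates are eliminated, capped at $rn$.
For a variable $v$, define $T_j^v$ in the same way on the other $n-1$ variables, using only the clauses that avoid $v$.
Then $T_j^v\geq T_j$.
Let $p=5/4$.
We show below that, uniformly in $j$ and $v$,
\begin{equation}\label{eqDelay}
\Erw[(T_j^v-T_j)^p]=O(1).
\end{equation}

Suppose that $T_{j+1}>T_j$.
A longest surviving $(j+1)$-candidate then has exactly $j+1$ unassigned variables $v$.
Each of them satisfies $T_j^v\geq T_{j+1}$.
Therefore,
$$(j+1)(T_{j+1}-T_j)^p\leq\sum_v(T_j^v-T_j)^p.$$
By~(\ref{eqDelay}) and Jensen's inequality, $\Erw[T_{j+1}-T_j]=O((n/(j+1))^{4/5})$.
Summing over $j$, we find $\Erw[T_{\lfloor\eps n\rfloor}-T_0]=O(\eps^{1/5}n)$ for $0<\eps<1$.

Since $u_k(r)=0$, w.h.p.\ some assignment violates at most $\eps n$ clauses at time $rn$.
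Unassigning one variable from each of these clauses shows that $T_{\lfloor\eps n\rfloor}=rn$ w.h.p.
For fixed $r'<r$, Markov's inequality now gives $\pr[T_0\leq r'n]\leq O(\eps^{1/5})+o(1)$.
As $\eps$ is arbitrary, $B_k(r'n)$ is satisfiable w.h.p.\ for every $r'<r$.
Hence $r_k\geq r$.

\head{Proof of~(\ref{eqDelay}).}
Let $\mathcal U_t$ be the set of $j$-candidates on the other $n-1$ variables that survive the clauses avoiding $v$ up to time $t$.
Let $c=kr/2$.
Let $\pi_t$ be the conditional probability, given $\mathcal U_t$, that a fresh batch $B_{k-1}(c)$ on these variables eliminates $\mathcal U_t$.
Then $\pi_t$ is non-decreasing in $t$.

Condition on the clauses that avoid $v$, and let $t<T_j^v$.
If $T_j\leq t$, then the clauses containing $v$ only positively eliminate all extensions of $\mathcal U_t$ by $v=0$.
Likewise, those containing $v$ only negatively eliminate all extensions by $v=1$.
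These two events are independent.
Each has probability at most $\pi_t+O(1/n)$, where the error accounts for clauses in which $v$ is repeated.
Thus $T_j\leq t$ has conditional probability at most $2\pi_t^2+O(n^{-2})$.

For $i\geq1$ let $\tau_i$ be the first time at which $\pi_t>2^{-i}$.
Then $\pi_t^2\leq4\sum_i4^{-i}\mathbf1\{t\geq\tau_i\}$.
Consequently,
\begin{equation}\label{eqDyadic}
\Erw[(T_j^v-T_j)^p]=p\,\Erw\int_0^{T_j^v}\mathbf1\{T_j\leq t\}(T_j^v-t)^{p-1}dt
\leq8\sum_{i\geq1}4^{-i}\,\Erw[(T_j^v-\tau_i)_+^p]+O(n^{p-2}).
\end{equation}

Fix $i$, and let $\omega=2^{-i}$ and $\ell=c(2c/\omega)^{1/(k-1)}$.
Considering the cases $x\geq c/\ell$ and $x<c/\ell$, we see that
$$cx^{k-1}\leq\ell x^k+\omega/2\qquad(0\leq x\leq1).$$
A random $h$-clause eliminates a non-empty set of candidates with probability $x^h$, where $x$ is the fraction of literals that are false under all of them.
By Fact~\ref{Fact_Poisson}, the probability that $B_{k-1}((1-\theta)c)+B_k(\theta\ell)$ eliminates $\mathcal U_t$ therefore has derivative at least $-\omega/2$ in $\theta$.
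Hence $B_k(\ell)$ eliminates $\mathcal U_t$ with probability at least $\pi_t-\omega/2$.

For large $n$, the clauses avoiding $v$ arrive at rate at least $1/2$.
So after time $\tau_i$, each interval of length $2\ell$ leaves no surviving candidate with conditional probability at least $\omega/2$.
Comparison with a geometric distribution gives
$$\Erw[(T_j^v-\tau_i)_+^p]=O\big((\ell/\omega)^p\big)=O\big(2^{ipk/(k-1)}\big)=O\big(2^{15i/8}\big),$$
because $k\geq3$.
Thus the series in~(\ref{eqDyadic}) is $O(1)$, which proves~(\ref{eqDelay}).
\qed

\end{document}
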